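\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The spectral type of the paperfolding Hamiltonian]
{The paperfolding Hamiltonian has pure point spectrum at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fibonacci, Thue--Morse and period-doubling Hamiltonians have purely
singular continuous spectrum at every nonzero coupling. The paperfolding
sequence is also two-valued and generated by a primitive substitution.
We prove that its Hamiltonian has pure point spectrum for every
$\lambda\ne0$. All eigenvalues are endpoints of spectral gaps, and all
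eigenfunctions decay like $\exp(-c|j|^{\gamma})$, where
$\gamma=0.76\ldots$ does not depend on the coupling or on the energy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and Main Result}

If an aperiodic potential comes from a primitive substitution, the spectrum
of the discrete Schr\"odinger operator is a Cantor set of Lebesgue measure
zero \cite{Lenz02,LTWW02,DL06}. Two questions remain: how large is this
set, and how is the spectral measure distributed on it?

The answer to the first question depends on the substitution. The Hausdorff
dimension of the Fibonacci spectrum tends to zero at large coupling
\cite{DEGT08}. For the Thue--Morse spectrum, Liu and Qu found a lower bound
that is uniform in the coupling \cite{LQ15}, and Liu and Lv recently showed
that the dimension equals one \cite{LL26}.

The second question amounts to asking whether there are eigenvalues, and
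here the classical models agree. There are none for the Fibonacci
\cite{Suto87,DL99}, period-doubling \cite{BBG91,Da01} and Thue--Morse
\cite{DP91,HKS95} sequences. The available criteria use long repetitions
or long palindromes in the potential; see the survey \cite{Da07}. They do
not apply to the paperfolding sequence, which has neither
\cite{PU79,Al97}. For the related Rudin--Shapiro sequence, subexponentially
localized states were observed numerically in \cite{DJR92}. The closest
rigorous result that we know is due to Eichinger and Gohlke \cite{EG21},
who found an eigenvalue for a non-primitive, non-minimal substitution at
suitable parameters. Avila and Damanik \cite{AD26} proved that pure point
spectrum is generic among all bounded potentials. There the essential
spectrum carries no spectral mass, whereas the spectrum of a primitive
substitution Hamiltonian is entirely essential.

This paper determines the spectral type for the paperfolding sequence
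\[
 v\bigl(2^k(2m+1)\bigr)=(-1)^m,\qquad k\ge0,\ m\in\Z .
\]
The sequence $v(1),v(2),\ldots$ is the image of the fixed point of the
primitive substitution
\[
 a\mapsto ab,\qquad b\mapsto cb,\qquad c\mapsto ad,\qquad d\mapsto cd
\]
under $a,b\mapsto1$ and $c,d\mapsto-1$. We have $v(2j)=v(j)=-v(-j)$ for
$j\ne0$. Let $v^\pm$ be the extension of $v$ to $\Z$ with $v^\pm(0)=\pm1$.
Both extensions lie in the subshift, since pointwise
\begin{equation}\label{shift}
 v^+(\,\cdot+k2^n)\longrightarrow v^{\pm}\quad(n\to\infty),
 \qquad\text{if } v(k)=\pm1 .
\end{equation}
It costs nothing to allow a real periodic background $Q$ whose period is a
power of two. The main case is $Q=0$. The paperfolding Hamiltonians act on
$\ell^2(\Z)$ by
\[
 (H^\pm_\lambda\psi)(j)=\psi(j+1)+\psi(j-1)
 +\bigl(\lambda v^\pm(j)+Q(j)\bigr)\psi(j).
\]
The position modulo a power of two can be read from a finite window of $v$,
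so the potential is a locally constant function on the subshift. By
\cite{DL06}, for $\lambda\neq0$ the two operators have the same spectrum
$\Sigma$, a Cantor set of Lebesgue measure zero.

Let $\varrho=1.69\ldots$ be the real root of $\varrho^3=\varrho^2+2$, and
put $\gamma=\log\varrho/\log2$.

\begin{thm}\label{thm:main}
For every real $\lambda\ne0$, the operators $H^+_\lambda$ and $H^-_\lambda$
have pure point spectrum. Every eigenvalue is an endpoint of a component of
$\R\setminus\Sigma$, and every eigenfunction $\psi$ satisfies
\begin{equation}\label{decay}
 -\infty<\limsup_{|j|\to\infty}\frac{\log|\psi(j)|}{|j|^{\gamma}}<0 .
\end{equation}
\end{thm}

Thus a classical two-valued substitution potential localizes all states at
arbitrarily weak coupling. At weak coupling this does not prevent
transport. For $H=H_\lambda^\pm$ put
\[
 \langle|X|^p\rangle(T)=\sum_j|j|^p\,\frac1T\int_0^\infty
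 e^{-2s/T}|\langle\delta_j,e^{-isH}\delta_1\rangle|^2\,ds .
\]

\begin{thm}\label{thm:transport}
If $Q=0$ and $0<|\lambda|<1$, then for every $p>0$,
\[
 \liminf_{T\to\infty}\frac{\log\langle|X|^p\rangle(T)}{\log T}\ge p-1 .
\]
\end{thm}

\paragraph{\textbf{Remark.}}
Theorem \ref{thm:main} concerns the paperfolding sequences $v^\pm$ and
their translates, which are dense in the subshift. We do not determine the
spectral type for almost every element of the subshift.

\subsection{Sketch of the main ideas}

Eliminating all sites except the multiples of $2^n$ leaves a Jacobi equation
with two alternating hoppings $t_n,t_n'$. Its diagonal entries at $0$ and
$2^n$ are two numbers $\phi_n,\eta_n$, and these four quantities obey a
closed recursion. Suppose that $|t'_n|\ll|t_n|\ll1$ and that $\eta_n$ is
small. Then the state at the origin is detuned from its nearest copy by
much more than the tunnelling amplitude between them. This configuration
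reproduces itself, with
\[
 \eta_{n+1}\approx\eta_n\,(\eta_{n-2}/2\lambda)^2 ,
\]
which gives \eqref{decay}. We call such a level $n$ trapping.

The main problem is to reach a trapping level when there is no large
parameter. We use the fact that $H^+_\lambda$ and $H^-_\lambda$ differ by a
rank one operator, so that their spectral measures are mutually singular.
By \eqref{shift}, a typical generalized eigenfunction of $H_\lambda^+$ is
therefore small near every site $k2^n$ with $v(k)=-1$, if $n$ is large.
These sites act as walls, however small $\lambda$ is. The recursion then
leaves only two possibilities: a trapping level, or a cycle of period three
governed by the maps $\theta\mapsto1\pm\theta^{-2}$. Along the cycle the
eigenfunction would be too large for Bessel's inequality.

This argument sees only the cyclic subspace of $\delta_0$. On its orthogonal
complement the eigenfunctions vanish at the origin and there are no walls.
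There the traces follow the Chebyshev map with a small deviation. Whenever
the orbit passes close to a new gap, the antisymmetry of $v$ separates the
two half-line Weyl functions, which is impossible on this subspace. But an
orbit that avoids the gaps forever can carry only absolutely continuous
spectrum. Hence the complement is trivial.

\subsection{Some remarks}

For the period-doubling sequence the same elimination gives $t_n=t_n'$, so
the detuning vanishes identically. This is the point where the two models
differ.

The splitting of a trace recursion into the Chebyshev map and a deviation
is the starting point of \cite{LL26}. It is used there to build a large
subset of the spectrum. We use the analogous splitting \eqref{cheb} to show
that a certain set carries no spectral mass. Elimination by Schur
complements, the Aronszajn--Donoghue theory of rank one perturbations
\cite{Si95}, and averaging near a resonance are standard tools. The last
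step of Sect.~5 is an elementary case of a phenomenon studied by Jones and
Poltoratski \cite{JP04}. Theorem \ref{thm:transport} is an application of a
criterion of Damanik and Tcheremchantsev \cite{DT03}.

\subsection{Structure of the paper}

Sect.~2 derives the recursion and the walls. Sect.~3 shows that a trapping
level produces an eigenfunction, and Sect.~4 shows that trapping levels
exist for almost every energy. Sect.~5 proves that $\delta_0$ is cyclic.
Both theorems are proved in Sect.~6.

\section{From the operator to a recursion}

The reflection $j\mapsto-j$ turns $H^-_\lambda$ into $H^+_{-\lambda}$, with
$Q$ reflected. Conjugation by $(-1)^j$ changes the signs of the operator,
of $\lambda$ and of $Q$. So in Sects.~2--5 we assume $\lambda>0$ and study
$H=H^+_\lambda$, with potential $V$. We also subtract a constant so that
$Q(0)=0$.

\subsection{Elimination}
A \emph{level} is an integer $n\ge1$ such that $N=2^n$ is a multiple of the
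period of $Q$. The multiples of $N$ are the \emph{nodes} of level $n$, and
$V(kN)=\lambda v^+(k)$. A node is a \emph{wall} if $V=-\lambda$ there. In
particular $-2N,-N,3N$ are walls, and $0,N,2N$ are not.

The word formed by $V$ strictly between $kN$ and $(k+1)N$ depends only on
the parity of $k$. Call it $W_n$ for even $k$ and $W_n'$ for odd $k$. Then
\[
 W_{n+1}=W_n\,\lambda\,W_n',\qquad W_{n+1}'=W_n\,(-\lambda)\,W_n' .
\]
Let $H_{W}$ be the finite Schr\"odinger matrix with potential $W$, and let
$p_n=\det(E-H_{W_n})$. If $p_n\neq0$, the off-diagonal corner entries of
$(E-H_{W_n})^{-1}$ equal $t_n=1/p_n$. Denote its first and last diagonal
entries by $l_n$ and $r_n$. Primed letters refer to $W_n'$. We omit the
index $n$ when possible, and write $+$ for $n+1$.

Let $\psi$ solve $H\psi=E\psi$ as a difference equation. For even $k$,
\begin{equation}\label{inner}
\begin{aligned}
 \psi(kN+1)&=l\,\psi(kN)+t\,\psi(kN+N),\\
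 \psi(kN+N-1)&=t\,\psi(kN)+r\,\psi(kN+N),
\end{aligned}
\end{equation}
and the same holds with primes for odd $k$. Put
\[
 e=E-r-l',\quad f=E-r'-l,\qquad
 \eta=e-\lambda,\quad \omega=e+\lambda,\quad \phi=f-\lambda .
\]
The equation at a node $h=kN$ becomes
\begin{equation}\label{nodes}
\begin{aligned}
 (e-V(h))\,\psi(h)&=t\,\psi(h-N)+t'\psi(h+N)&&(k\text{ odd}),\\
 (f-V(h))\,\psi(h)&=t'\psi(h-N)+t\,\psi(h+N)&&(k\text{ even}).
\end{aligned}
\end{equation}
If $\psi(0)=1$, the cases $k=0,1,-1,2$ read
\begin{align}
 \phi&=t\,\psi(N)+t'\psi(-N),\label{s0}\\
 \eta\,\psi(N)&=t+t'\psi(2N),\label{s1}\\
 \omega\,\psi(-N)&=t'+t\,\psi(-2N),\label{sm}\\
 \phi\,\psi(2N)&=t'\psi(N)+t\,\psi(3N).\label{s2}
\end{align}
Eliminating the odd nodes gives $p_+=pp'\eta$, $p_+'=pp'\omega$ and
\begin{equation}\label{rec}
\begin{aligned}
 t_+&=tt'/\eta,& l_+&=l+t^2/\eta,& r_+&=r'+t'^2/\eta,\\
 t_+'&=tt'/\omega,& l_+'&=l+t^2/\omega,& r_+'&=r'+t'^2/\omega .
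\end{aligned}
\end{equation}
Consequently, with the \emph{detuning} $d=\eta-\phi$,
\begin{equation}\label{rec2}
 \eta_+=\phi-\frac{t'^2}{\eta}-\frac{t^2}{\omega},\qquad
 d_+=\frac{2\lambda(t^2-t'^2)}{\eta\omega}.
\end{equation}
All these quantities are defined at all levels unless $E$ lies in the
countable set $Z$ of zeros of the polynomials $p_n,p_n'$.

\subsection{Spectral measures and walls}
Let $\nu_\pm$ be the spectral measures of $\delta_{\pm1}$ for the Dirichlet
restrictions of $H$ to $\pm j\ge1$. Put
\[
 m_\pm(z)=\int\frac{d\nu_\pm(E)}{E-z},\qquad F(z)=z+m_+(z)+m_-(z).
\]
The spectral measure $\mu^\pm$ of $\delta_0$ for $H^\pm_\lambda$ has Borel
transform $1/(\pm\lambda-F)$. All four measures are singular, because the
essential spectra lie in $\Sigma$. A singular measure is carried by the set
where its Poisson integral tends to infinity. Hence \cite{Si95}
\begin{equation}\label{carriers}
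\begin{gathered}
 \mu^\pm\text{ is carried by }\{E:F(E+i0)=\pm\lambda\},\\
 \nu_\pm\text{ are carried by }\{E:\Im F(E+i0)=\infty\}.
\end{gathered}
\end{equation}
The following proposition is proved in Sect.~5, independently of the rest
of this section and of Sects.~3 and~4.

\begin{prop}\label{cyclic}
The vector $\delta_0$ is cyclic for $H^+_\lambda$ and for $H^-_\lambda$.
\end{prop}

Write $\mu=\mu^+$, and let $\mu_j$ be the spectral measure of $\delta_j$
for $H$. Identify $\ell^2(\Z)$ with $L^2(\mu)$, so that $\delta_0$ is the
constant $1$ and $H$ is multiplication by $E$. Let $E\mapsto\psi_E(j)$ be
the function corresponding to $\delta_j$. For $\mu$-a.e.\ $E$, the sequence
$\psi_E$ is a real solution with $\psi_E(0)=1$, and
\begin{equation}\label{bessel}
 \int\psi_E(j)\psi_E(j')\,d\mu=\delta_{jj'},\qquad
 \psi_E(j)^2\,d\mu=d\mu_j .
\end{equation}

\begin{lemm}\label{walls}
If $v(k)=-1$ and $j\in\Z$, then $\psi_E(k2^n+j)\to0$ in $\mu$-measure as
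$n\to\infty$.
\end{lemm}

\begin{proof}
By \eqref{shift}, the measures $\mu_{k2^n+j}$ converge weakly to the
spectral measure of $\delta_j$ for $H^-_\lambda$. By Proposition
\ref{cyclic}, the limit is absolutely continuous with respect to $\mu^-$.
By \eqref{carriers}, there are compact sets $K$ with $\mu^-(K)=0$ and
$\mu(\R\setminus K)$ arbitrarily small. For such $K$,
\[
 \int_K\psi_E(k2^n+j)^2\,d\mu=\mu_{k2^n+j}(K)\longrightarrow0. \qedhere
\]
\end{proof}

\section{Trapping levels and eigenfunctions}

We call level $n$ \emph{$\varepsilon$-trapping} at $E$ if $pp'\ne0$ and
\[
 |t|\le\varepsilon^3,\qquad |\eta|\le\varepsilon^2,\qquad
 |t'|\le\varepsilon|t| .
\]

\begin{lemm}\label{trap}
For every $B\ge1$ there is $\varepsilon>0$ with the following property.
Let $\psi$ be a real solution at energy $E$ with $\psi(0)=1$. Suppose that
level $n_0$ is $\varepsilon$-trapping and that
$|\psi(\pm2^{n_0+i})|\le B2^i$ for all $i\ge0$. Then $\psi$ satisfies
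\eqref{decay}, and $E$ is an endpoint of a component of $\R\setminus\Sigma$.
\end{lemm}

\begin{proof}
Put $B_n=B2^{n-n_0+1}$, which bounds $|\psi(\pm N)|$ and $|\psi(\pm2N)|$.
Let $\varepsilon_{n_0}=\varepsilon$ and
$\varepsilon_{n+1}=\varepsilon_n^{5/4}$. If $\varepsilon$ is small, then
$B_n\varepsilon_n^{1/4}$ is as small as we wish for all $n\ge n_0$, and it
tends to zero. Constants below depend only on $\lambda$.

Suppose level $n$ is $\varepsilon_n$-trapping. Then $\omega\ge\lambda$. By
\eqref{s1}, $\eta\ne0$ and $|t/\eta|\le2B_n$. By \eqref{s0},
$|\phi|\le2B_n|t|$. So \eqref{rec} and \eqref{rec2} give
\[
 |t_+|\le2B_n\varepsilon_n^4,\qquad
 |\eta_+|\le CB_n\varepsilon_n^3,\qquad
 |t_+'/t_+|=|\eta/\omega|\le C\varepsilon_n^2 .
\]
Hence level $n+1$ is $\varepsilon_{n+1}$-trapping, and this continues for
all $n\ge n_0$.

\smallskip
\emph{Decay at the nodes.} Write $\sim$ when a ratio tends to $1$ as
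$n\to\infty$. By \eqref{rec2}, $d_+\sim t^2/\eta$. By \eqref{s0} at level
$n+1$, we have $\phi_+=O(B_nt_+)=o(t^2/\eta)$. Therefore
\[
 \eta_{n+1}\sim\frac{t_n^2}{\eta_n},\qquad
 \frac{t_{n+1}}{\eta_{n+1}}\sim\frac{t_n'}{t_n}
 \sim\frac{\eta_{n-1}}{2\lambda},\qquad
 \eta_{n+1}\sim\eta_n\Bigl(\frac{\eta_{n-2}}{2\lambda}\Bigr)^2 .
\]
Thus $\eta_n$ eventually has constant sign, and $s_n=\log|2\lambda/\eta_n|$
satisfies
\[
 s_n\to\infty,\qquad s_{n+1}=s_n+2s_{n-2}+o(1).
\]
Comparing $s_n\pm1$ with solutions of the exact recurrence gives
$s_n\asymp\varrho^n$. By \eqref{s1} and \eqref{sm},
\[
 |\psi(2^n)|\sim|t_n/\eta_n|\sim e^{-s_{n-2}},\qquad
 \psi(-2^n)=O(B_nt_n)=O(\eta_n).
\]

\emph{Decay between the nodes.} Let $D_n$ be the largest modulus attained
by a solution on $W_n$ or $W_n'$ whose values at the two adjacent nodes are
$(1,0)$ or $(0,1)$. At level $n+1$, the value of such a solution at the
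middle node is one of $t/\eta$, $t'/\eta$, $t/\omega$, $t'/\omega$. Hence
$D_{n+1}\le D_n(1+C|t_n/\eta_n|)$, and $D_n$ is bounded. For
$2^n\le\pm j\le2^{n+1}$ we get
\[
 |\psi(j)|\le D_n\bigl(|\psi(\pm2^n)|+|\psi(\pm2^{n+1})|\bigr).
\]
Since $\varrho^n=(2^n)^\gamma$, this proves \eqref{decay}. In particular
$E\in\Sigma$.

\smallskip
\emph{The gap.} Fix a large level $n_1$, beyond which $\eta_n$ has constant
sign. For $m>n_1$, let $J(E')$ be the Schur complement of $E'-H_{W_m}$ on
the nodes of level $n_1$. It is the tridiagonal matrix in \eqref{nodes}.
For $E'$ in a neighborhood of $E$ that does not depend on $m$, the number
of eigenvalues of $H_{W_m}$ below $E'$ is a constant plus the number of
positive eigenvalues of $J(E')$. If we continue the elimination at $E'=E$,
the pivots are $\omega_n>0$ at the walls and $\eta_n$ at the other nodes.

If $\eta_n>0$, then $J(E)$ is positive definite, so the count cannot
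increase to the right of $E$. If $\eta_n<0$, the number of positive
eigenvalues of $J(E)$ is the number of walls. The principal submatrix of
$J(E')$ on the walls has diagonal close to $2\lambda$ and small
off-diagonal entries, so it is positive definite. Hence the count cannot
decrease to the left of $E$. In both cases an open interval with endpoint
$E$ contains no eigenvalue of any $H_{W_m}$. By \eqref{shift}, $H$ is a
strong limit of translates of these matrices, so the interval misses
$\Sigma$.
\end{proof}

\section{From walls to trapping levels}

We prove the following statement.

\begin{prop}\label{ae}
For $\mu$-a.e.\ $E$, the solution $\psi_E$ satisfies the hypotheses of
Lemma \ref{trap} for some $B$ and $n_0$.
\end{prop}

Consider a sequence of levels $m\to\infty$, energies $E_m\notin Z$, and real
solutions $\psi=\psi^{(m)}$ at $E_m$ with $\psi(0)=1$. We call the sequence
\emph{admissible} if $\psi(1)=O(1)$ and, for each fixed $k\in\Z$,
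\[
 \psi(k2^m)=O(1),\qquad\text{and}\qquad
 \psi(k2^m),\ \psi(k2^m+1)\to0\ \text{ if }v^+(k)=-1 .
\]
In this setting a level means $n=m+s$ with $s\ge0$ fixed, and all limits
are taken as $m\to\infty$. Put $M_n=\max(|t_n|,|t_n'|)$. A level is
\emph{small} if $M\to0$ and $\eta\to0$. It is \emph{trapping} if moreover
$t'=o(t)$. For a finite set $S$ of positive integers, put
\[
 h_S(n)=\sum_{j\in S}2^{n+3j-2}.
\]
We need two lemmas, whose proofs follow that of the proposition.

\begin{lemm}\label{dich}
Every admissible sequence has a subsequence along which one of the
following holds.

(i) Some level is trapping.

(ii) There are $s\in\{0,\ldots,4\}$ and nonzero real numbers
$\theta_1,\theta_2,\ldots$ with
$\theta_{j+1}\in\{1+\theta_j^{-2},1-\theta_j^{-2}\}$ such that
$\psi(h_S(m+s))\to\prod_{j\in S}(-\theta_j)$ for every finite $S$.
\end{lemm}

\begin{lemm}\label{product}
Let $a=10^4$. Uniformly over all sequences $(\theta_j)$ as in (ii),
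\[
 (a+1)^{-k}\prod_{j=1}^k\bigl(a-\tfrac23\theta_j+\theta_j^2\bigr)
 \longrightarrow\infty\qquad(k\to\infty).
\]
\end{lemm}

\begin{proof}[Proof of Proposition \ref{ae}]
Suppose the hypotheses fail on a set $K$ with $\mu(K)=4c>0$. Fix $k$ so that
the expression in Lemma \ref{product} always exceeds $10/c$. Define
\[
 \Lambda=\begin{pmatrix}a&1/3\\1/3&1\end{pmatrix},\qquad
 \Psi_n=\bigl(\psi_E(h_S(n))\bigr)_{S\subset\{1,\ldots,k\}},\qquad
 P_n=\langle\Lambda^{\otimes k}\Psi_n,\Psi_n\rangle\ge0 .
\]
The sites $h_S(n)$ are distinct, so \eqref{bessel} gives
$\int P_n\,d\mu=(a+1)^k$. By Chebyshev's inequality and \eqref{bessel},
there is $B$ such that, for every $m$, each of the following two conditions
fails on a set of measure at most $c$:
\begin{gather}
 P_{m+s}\le(5/c)(a+1)^k\quad\text{for }0\le s\le4,\label{c1}\\
 |\psi_E(1)|\le B\quad\text{and}\quad
 |\psi_E(j2^m)|\le B(1+|j|)\ \text{ for all }j\in\Z.\label{c2}
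\end{gather}
By Lemma \ref{walls}, we can choose $E_m\in K$ satisfying \eqref{c1} and
\eqref{c2} so that the solutions $\psi_{E_m}$ also satisfy the condition
at the walls in the definition of admissibility.

Assume first that $E_m\notin Z$, and apply Lemma \ref{dich}. In case (i),
by \eqref{c2}, the hypotheses of Lemma \ref{trap} hold at $E_m$ for large
$m$. This contradicts $E_m\in K$. In case (ii),
$\Psi_{m+s}\to\bigotimes_j(1,-\theta_j)$, and so
\[
 P_{m+s}\longrightarrow\prod_{j\le k}
 \bigl(a-\tfrac23\theta_j+\theta_j^2\bigr)>(10/c)(a+1)^k .
\]
This contradicts \eqref{c1}.

If $E_m\in Z$, apply Lemma \ref{dich} at a nearby energy outside $Z$, with
the same $\psi(0)$ and $\psi(1)$. Take it so close that $\psi(j)$ for
$|j|\le4^m$, and $p_n,p_n'$ for $n\le2m$, change by at most $1/m$. Case (i)
says that $|p|\to\infty$, $p=o(p')$ and $p_+=o(pp')$. So both cases pass
back to $E_m$, and we reach the same contradictions.
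\end{proof}

\subsection{Proof of Lemma \ref{dich}}
By a diagonal argument, we may assume that each quantity considered below
has a limit in $\R\cup\{\infty\}$. Assume that no level is trapping. By
\eqref{s0}, \eqref{s1} and \eqref{sm}, at every level we have $\phi=O(M)$
and
\begin{equation}\label{dom}
 t'=o(t)\ \Rightarrow\ t/\eta=\psi(N)+o(1)=O(1),\qquad
 t=o(t')\ \Rightarrow\ t'/\omega\to0 .
\end{equation}

\emph{Step 1. At a small level, $d=o(M)$, the limit $\theta=\lim t/t'$ is
finite, and}
\begin{equation}\label{copy}
 \psi(h+2N)=-\theta\,\psi(h)+o(1)
 \quad\text{\emph{for each fixed multiple $h$ of $4N$.}}
\end{equation}
If $M=O(\eta)$, then \eqref{rec} and \eqref{rec2} show that the next level
is trapping. Hence $\eta=o(M)$. By \eqref{s1}, $t+t'\psi(2N)=o(M)$. So
$t=O(t')$ and $M\asymp|t'|$. Equation \eqref{nodes} at $h+N$ now gives
\eqref{copy}. Combining \eqref{s0}, \eqref{s1} and \eqref{s2},
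\[
 (t^2+t'^2)\,\psi(N)+tt'\bigl(\psi(-N)+\psi(3N)\bigr)
 =\phi\,\eta\,\psi(N)=o(M^2).
\]
Since $-N$ and $3N$ are walls, $\psi(N)\to0$. Then $\phi=o(M)$ by
\eqref{s0}, and so $d=o(M)$.

\smallskip
\emph{Step 2. If $M_n=O(1)$ and $\eta_n\omega_n\to0$, then level $n+2$ is
not small.}
We have $t_{n+1}/t'_{n+1}=\omega_n/\eta_n$ and
$\omega_n^2-\eta_n^2=4\lambda e_n$. So \eqref{rec} and \eqref{rec2} give
the identity
\begin{equation}\label{ratio}
 \frac{|d_{n+2}|}{M_{n+2}}=
 \frac{8\lambda^2|e_n|}
 {|\eta_n\omega_n|\,\max(|\eta_{n+1}|,|\omega_{n+1}|)} .
\end{equation}
Under our hypotheses $|e_n|\to\lambda$, and
$\eta_{n+1}=O(1/|\eta_n\omega_n|)$ by \eqref{rec2}. Thus \eqref{ratio} is
bounded below, and Step 1 applies.

\smallskip
\emph{Step 3. If $M_n=O(1)$, $t_nt_n'\to0$ and $\omega_n\to0$, then level
$n+1$ is small, with $\theta=0$.}
At level $n+1$ we have $t\to0$ and $t=o(t')$, so $t'/\omega\to0$ by
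\eqref{dom}. If $\eta_{n+1}\to0$, then $t'\to0$ and we are done. Otherwise
$\omega=O(\eta)$ at this level, so $t'/\eta\to0$ as well. Then
$M_{n+2}\to0$ and $d_{n+2}\to0$. So level $n+2$ is small, contrary to
Step 2.

\smallskip
\emph{Step 4. If level $n$ is small, then $\theta\ne0$, level $n+3$ is
small, and its ratio is $1\pm\theta^{-2}$.}
At level $n+1$ we have $t'\to0$ and $t'=o(t)$. By \eqref{dom} and
\eqref{copy}, $t_{n+1}/\eta_{n+1}\to-\theta$. Let
$X=\lim\eta_{n+1}\in\R\cup\{\infty\}$. If $X=0$, level $n+1$ is trapping.
If $X=-2\lambda$, Step 3 applies at level $n+1$ and makes level $n+2$
small, contrary to Step 2. Thus $X\ne0,-2\lambda$. By \eqref{rec} and
\eqref{rec2},
\[
 M_{n+2}\to0,\qquad
 \eta_{n+2}=d_{n+2}+o(1)\longrightarrow
 Y=2\lambda\theta^2\frac{X}{X+2\lambda},
\]
where the fraction is $1$ if $X=\infty$. By Step 2, $Y\ne0$, and so
$\theta\ne0$.

This holds for every small level. It follows that the hypotheses of Step 3
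are never satisfied. In particular $Y\ne-2\lambda$, and so level $n+3$ is
small. By Step 1 and \eqref{ratio},
$e_{n+1}/(\eta_{n+1}\omega_{n+1})\to0$. Hence $X=\infty$ or $X=-\lambda$,
that is, $Y=\pm2\lambda\theta^2$. Finally,
\[
 t_{n+3}/t_{n+3}'=\omega_{n+2}/\eta_{n+2}\longrightarrow1\pm\theta^{-2}.
\]

\emph{Step 5. One of the levels $m,\ldots,m+4$ is small.}
By \eqref{inner}, $l=\psi(1)-t\psi(N)$ and
$\psi(1-2N)=l_+'\psi(-2N)+t_+'$. Using \eqref{rec} and \eqref{s1}, we get
\[
 \psi(1-2N)-\psi(1)\psi(-2N)
 =t_+'\Bigl(1-\psi(-2N)\bigl(\psi(2N)+2\lambda\psi(N)/t'\bigr)\Bigr).
\]
The left side tends to zero, since $-2N$ is a wall. So $t'\to0$ at level
$m$ or at level $m+1$.

If $t'\to0$ and $t\not\to0$ at some level, then $t_+\to0$ by \eqref{dom}.
If $t\to0$ and $t'\not\to0$, then \eqref{dom} gives $t'/\omega\to0$ and
$|\omega|\to\infty$, so $M_+\to0$. Hence $M_n\to0$ for some $n\le m+3$.
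At this level $\omega\not\to0$, by Step 4. If $\eta\to0$ the level is
small. Otherwise the next level is small, by \eqref{rec} and \eqref{rec2}.

\smallskip
Let $m+s$ be the level found in Step 5. By Step 4 all levels $m+s+3(j-1)$
are small, and their ratios $\theta_j$ obey the recursion in (ii). The
limits in (ii) follow by applying \eqref{copy} to the elements of $S$ in
decreasing order. \qed

\subsection{Proof of Lemma \ref{product}}
We have
\[
 \bigl(a-\tfrac23\theta+\theta^2\bigr)-(a+1)\ \ge\
 w(\theta):=\tfrac23\Bigl(\min(\theta^2,6)
 +\tfrac12\min\bigl((\theta-1)^2,6\bigr)-2\Bigr),
\]
with equality if the truncations are removed, and $|w|\le5$. Put
$u_j=\theta_j^2$. Then $(\theta_{j+1}-1)^2=u_j^{-2}$, so
\[
 \sum_{j\le k}w(\theta_j)=\tfrac23\sum_{j\le k}\bigl(G(u_j)-2\bigr)+O(1),
 \qquad G(u)=\min(u,6)+\tfrac12\min(u^{-2},6).
\]
Here $G\ge1.5$ everywhere, and $G\ge2.06$ outside $I=(0.58,2)$. Let
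$u\in I$ and $u'=(1\pm1/u)^2$. There are three cases.
\begin{itemize}
\item For the plus sign, $u'\ge9/4$ and
$G(u)+G(u')\ge\min(u+u',6)\ge1+2\sqrt2+\frac14$.
\item For the minus sign and $u\ge2/3$, we have $u'\le1/4$ and $G(u')\ge3$.
\item For the minus sign and $u<2/3$, we have $u'<0.53$, $G(u)\ge1.79$ and
$G(u')\ge2.3$.
\end{itemize}
In each case $u'\notin I$ and $G(u)+G(u')\ge4.06$. Pairing each index with
$u_j\in I$ with its successor, we obtain
$\sum_{j\le k}w(\theta_j)\ge0.02k-O(1)$. Since $\log(1+x)\ge x-x^2$ for
$|x|\le1/2$, the logarithm of the expression in the lemma is at least
\[
 \frac{0.02k-O(1)}{a+1}-\frac{25k}{(a+1)^2}\longrightarrow\infty. \qed
\]

\section{From Chebyshev dynamics to cyclicity}

We now prove Proposition \ref{cyclic}. Suppose that $\xi$ is orthogonal to
the cyclic subspace of $\delta_0$ for $H_\lambda^+$ or $H_\lambda^-$. Then
all iterates of $\xi$ vanish at $0$. So they are also its iterates under
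the two half-line operators, and their values at $1$ and $-1$ add up to
zero. If $\xi_\pm\in L^2(\nu_\pm)$ represent the two halves of $\xi$, it
follows that all moments of $\xi_+\nu_++\xi_-\nu_-$ vanish. Thus it
suffices to show that $\nu_+$ and $\nu_-$ are mutually singular.

Suppose instead that there is a nonzero positive measure $\nu$ with
$\nu\le\nu_+$ and $\nu\le\nu_-$. We use the relative Fatou theorem
\cite{Do59}: for finite positive measures $\nu',\nu$, the ratio of their
Poisson integrals converges nontangentially to $d\nu'/d\nu$ at
$\nu$-a.e.\ point. So for $\nu$-a.e.\ $E$, as $z\to E$ nontangentially,
\begin{equation}\label{fatou}
 \Im F(z)\to\infty,\qquad
 \frac{\Im m_+(z)}{\Im m_-(z)}\ \text{ has a limit in }(0,\infty).
\end{equation}

\subsection{The trace recursion}
Let $V_n$ be obtained from $V$ by putting $0$ at the nodes of level $n$. It
has period $2N$. The trace of its monodromy matrix is
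$x_n=pp'(ef-t^2-t'^2)$. The polynomials $g_n=pp'e$ and $g_n'=pp'f$ are the
characteristic polynomials of the words $W_n0W_n'$ and $W_n'0W_n$.
From \eqref{rec},
\begin{equation}\label{cheb}
 x_+=x^2-2-\lambda^2g'^2,\qquad
 2g=p_++p_+',\qquad g_+-g_+'=2\lambda(p'^2-p^2).
\end{equation}

\begin{lemm}\label{start}
There is $c>0$ such that, for all $E$ in a set of positive $\nu$-measure,
there is a sequence of levels $n\to\infty$ along which
$c\le|x_n|\le2-c$ and $g_n,g_n'\to0$.
\end{lemm}

\begin{proof}
Let $u=u_E$ be the solution with $u(0)=0$ and $u(\pm1)=\pm1$. On each
half-line its values are, up to sign, the orthonormal polynomials of
$\nu_\pm$. Hence the formula $(T\xi)(j)=\int\xi(E)u_E(j)\,d\nu$ defines an
operator $T:L^2(\nu)\to\ell^2(\Z)$ with $\|T\|^2\le2$. It intertwines
multiplication by $E$ with $H$, and $T^*\delta_j=u(j)$. So $u(j)$ is
bounded in $L^2(\nu)$, it tends weakly to zero as $|j|\to\infty$, and
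\[
 \int_Ku(j)^2\,d\nu\le2\mu_j(K)\quad\text{for every Borel set }K.
\]
Now $\mu_{\pm2^n}\to\mu^\pm$ weakly, and $\nu\perp\mu^\pm$ by
\eqref{carriers}. Taking $K$ compact with $\mu^\pm(K)=0$, we find that
$p_n=u(N)$ and $p_n'=-u(-N)$ tend to zero in $\nu$-measure. By
\eqref{cheb}, so do $g_n$ and $g_n'$.

By \eqref{inner}, $u(N-1)=pr$ and $u(1-N)=-p'l'$. Together with
\eqref{rec} this gives the polynomial identities
\begin{align*}
 x_n&=u(1-2N)-u(2N-1)+Eg_n-\lambda p_np_n'(r_n'-l_n),\\
 p_np_n'(r_n'-l_n)&=p_n'\,u(N-1)+p_n\,u(1-N)
 -2\lambda\bigl(p_{n-1}^2+p_{n-1}'^{\,2}\bigr).
\end{align*}
So, up to an error that tends to zero in measure, $x_n$ is a bounded and
weakly null sequence in $L^2(\nu)$. In particular $(x_n)$ is tight, and it
does not converge to $2$ in measure.

We also have $x_{n+1}=x_n^2-2+o(1)$ in measure. Points outside $[-2,2]$
escape to infinity under $x\mapsto x^2-2$, so tightness gives
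$\nu\{|x_n|\ge2+c\}\to0$ for every $c>0$. If in addition
$\nu\{c\le|x_n|\le2-c\}\to0$ for every $c>0$, then
$\dist(x_n,\{0,\pm2\})\to0$ and $x_{n+2}\to2$ in measure, which is
impossible. So for some $c$ these sets have measure bounded below along a
subsequence. Thin it out so that $g_n,g_n'\to0$ almost everywhere, and take
the upper limit of the sets.
\end{proof}

Fix an energy $E$ that satisfies \eqref{fatou} and the conclusion of Lemma
\ref{start}.

\subsection{Elliptic levels}
Call level $n$ \emph{elliptic} if $|x_n|<2$. Then the equation with
potential $V_n$ has a solution $\chi=\chi_n$ with
\[
 \chi(j+2N)=e^{i\alpha}\chi(j),\qquad \chi(0)>0,\qquad
 \Im\bigl(\chi(j+1)\overline{\chi(j)}\bigr)=1,
\]
where $x_n=2\cos\alpha$. Put
\[
 b_n=\lambda\max\bigl(\chi(0)^2,|\chi(N)|^2\bigr),\qquad
 \epsilon_n=\frac{b_n}{|\sin2\alpha|},\qquad
 \Gamma_n=\sum_{j=1}^{2N}|\chi(j)|^2 .
\]
The normalization gives $\Gamma_n\ge2N$. The solution
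$\Im(\chi(j)\overline{\chi(0)})$ has initial values $0,1$, so
$g_n=\chi(0)^2\sin\alpha$. Likewise $g_n'=|\chi(N)|^2\sin\alpha$. Thus
$\epsilon_n\to0$ along the sequence in Lemma \ref{start}.

Let $\psi$ solve the equation at energy $E$ with potential $V_n+w$, where
$w$ may be complex. Define $A_j,B_j$ by
$\psi=A_j\chi+B_j\overline\chi$ at the sites $j$ and $j+1$. Variation of
parameters gives
\begin{equation}\label{vp}
 \binom{A_j}{B_j}=\bigl(I+w(j)\mathcal N_j\bigr)\binom{A_{j-1}}{B_{j-1}},
 \qquad
 \mathcal N_j=\frac i2
 \begin{pmatrix}|\chi(j)|^2&\overline{\chi(j)}^{\,2}\\
 -\chi(j)^2&-|\chi(j)|^2\end{pmatrix},
\end{equation}
and $|A_j|^2-|B_j|^2=\Im(\psi(j+1)\overline{\psi(j)})$.

An elliptic level is \emph{wide} if $|\cos\alpha|\le3/4$.

\begin{lemm}\label{doubling}
There are absolute constants $\epsilon_*,C>0$ with the following property.
If level $n$ is elliptic and $\epsilon_n\le\epsilon_*$, then there is a
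first wide level $n'>n$. It satisfies
\[
 b_{n'}\le2b_n,\qquad \Gamma_{n'}\le C\,\Gamma_n/|\sin2\alpha_n|,
\]
and at level $n'$ we have
\begin{equation}\label{phase}
 |\chi(N)^2/\chi(0)^2-e^{i\alpha}|\le1/4 .
\end{equation}
\end{lemm}

\begin{proof}
On $(0,4N]$, the potentials $V_{n+1}$ and $V_n$ differ only at $N$ and
$3N$, by $\pm\lambda$. By \eqref{vp}, the monodromy matrix of $V_{n+1}$ in
the coordinates $(A,B)$ is
$\operatorname{diag}(e^{2i\alpha_n},e^{-2i\alpha_n})+O(b_n)$. The two
unperturbed eigenvalues are at distance $b_n/\epsilon_n$ from the real
axis. So for small $\epsilon_*$, level $n+1$ is elliptic, and
\[
 \alpha_{n+1}=2\alpha_n+O(b_n),\qquad
 \chi_{n+1}(j)=\chi_n(j)\bigl(1+O(\epsilon_n)\bigr)\quad(0\le j\le4N).
\]
Hence $b_{n+1}\le b_n(1+O(\epsilon_n))$ and
$\Gamma_{n+1}=2\Gamma_n(1+O(\epsilon_n))$. Also \eqref{phase} holds at
level $n+1$, since $\chi_n(2N)=e^{i\alpha_n}\chi_n(0)$.

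If level $n+1$ is not wide, then
\[
 \epsilon_{n+1}=\frac{b_{n+1}}{2|\sin\alpha_{n+1}||\cos\alpha_{n+1}|}
 \le\tfrac23\epsilon_n\bigl(1+O(\epsilon_n)\bigr)\le\tfrac34\epsilon_n ,
\]
and we can repeat the step. The factors $1+O(\epsilon_j)$ have product
$1+O(\epsilon_n)$. At a level $j$ that is not wide, the next step multiplies
$\dist(\alpha,\pi\Z)$ by $2+O(\epsilon_j)$. Since
$\dist(\alpha_{n+1},\pi\Z)\asymp|\sin2\alpha_n|$, a wide level $n'$ is
reached with $2^{n'-n}=O(1/|\sin2\alpha_n|)$.
\end{proof}

\begin{lemm}\label{averaging}
Consider a sequence of wide levels $n\to\infty$ satisfying \eqref{phase},
and real numbers $L\to\infty$. Put $y=2/(L\Gamma_n)$.

(i) If $Lb_n\to0$, then $\chi(0)^2F(E+y\zeta)\to2i$ locally uniformly for
$\Im\zeta>0$.

(ii) If $Lb_n=1$ and $\cos\alpha=O(b_n)$, then along a subsequence
$(\Im m_+/\Im m_-)(E+y\zeta)$ converges to a nonconstant function of
$\zeta$.
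\end{lemm}

\begin{proof}
Use \eqref{vp} with $w=V-V_n-y\zeta$, and measure distance by
$s=j/(2NL)$. The sum of $\|w(j)\mathcal N_j\|$ over one period is $O(1/L)$.
So solutions with bounded initial coordinates converge along subsequences,
locally uniformly in $s$. The limits solve the linear differential equation
whose coefficient is the derivative in $s$ of the limit of the partial sums
of $w(j)\mathcal N_j$. We compute these sums.

The term $-y\zeta$ contributes $\operatorname{diag}(-i\zeta s,i\zeta s)$.
Its off-diagonal part is $O(1/L)$, because the partial sums of
$e^{2ik\alpha}$ are bounded at a wide level. In case (i) the nodes
contribute $O(Lb_n)\to0$.

In case (ii) we may assume that $e^{2i\alpha}=-e^{2i(\zeta_0+o(1))/L}$ with
$\zeta_0$ real, and that $L\lambda\chi(N)^2/2\to\kappa$. Since
$e^{i\alpha}$ approaches $\pm i$, \eqref{phase} gives $\Im\kappa\ne0$. At
the node $2kN$, $k\neq0$, the potential is $\lambda v(k)$. The partial sums
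of $v(k)$ and of $(-1)^kv(k)$ grow at most logarithmically, because
$v(2k)=v(k)$ and $v$ alternates on the odd integers. By summation by parts,
these nodes contribute nothing. At the node $(2k+1)N$ the potential is
$\lambda(-1)^k$, and $\chi^2=\chi(N)^2e^{2ik\alpha}$. These nodes cancel on
the diagonal and add up off the diagonal. The limit equation is therefore
\[
 A'=-i\zeta A+i\overline\kappa\,e^{-2i\zeta_0s}B,\qquad
 B'=i\zeta B-i\kappa\,e^{2i\zeta_0s}A .
\]
It also covers case (i), with $\kappa=0$.

The Weyl solution on the right has $|A_j|\le|B_j|$ for all $j\ge0$. The
limit equation gives
\[
 (|A|^2-|B|^2)'=2\Im\zeta\,(|A|^2+|B|^2).
\]
So any limit of these solutions, normalized by $B_0=1$, is square integrable
at $+\infty$. The left side is treated in the same way. The substitution
$(A,B)=(e^{-i\zeta_0s}\tilde A,e^{i\zeta_0s}\tilde B)$ makes the
coefficients constant. We find at $s=0$ that $A/B=\overline\kappa q$ for
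the right solution and $B/A=\kappa q$ for the left solution, where
\[
 q=\Bigl(\zeta-\zeta_0+\sqrt{(\zeta-\zeta_0)^2-|\kappa|^2}\Bigr)^{-1}
\]
and the square root has positive imaginary part.

Write $\chi(\pm1)/\chi(0)=c_\pm\pm i/\chi(0)^2$, with $c_\pm$ real and
$c_++c_-=E$. Since $m_\pm=-\psi(\pm1)/\psi(0)$ for the Weyl solutions,
at $z=E+y\zeta$ we get
\[
 \chi(0)^2(m_++c_+)\to i\,\frac{1-\overline\kappa q}{1+\overline\kappa q},
 \qquad
 \chi(0)^2(m_-+c_-)\to i\,\frac{1-\kappa q}{1+\kappa q}.
\]
The convergence is locally uniform, as these are Herglotz functions of
$\zeta$. For $\kappa=0$ this proves (i), because $\chi(0)^2y\le2/L$. In
case (ii) the ratio of imaginary parts tends to
$|1+\kappa q|^2/|1+\overline\kappa q|^2$. This function tends to $1$ as
$\zeta\to i\infty$. It is never equal to $1$, since $\Im\kappa\ne0$ and
$\Im q\ne0$.
\end{proof}

\subsection{Proof of Proposition \ref{cyclic}}
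We first show that there are infinitely many wide levels and that
$\epsilon_n\to0$ along them. Fix $\epsilon\in(0,\epsilon_*]$, and let $n_k$
be the levels from Lemma \ref{start}. By \eqref{fatou}, we can choose
$\tau_k\to0$ so slowly that $\tau_k\ge b_{n_k}$ and
\[
 \tau_k\inf\{|F(E+iy)|:0<y\le2^{-n_k}\}\longrightarrow\infty .
\]
Starting from $n_k$, apply Lemma \ref{doubling} repeatedly. Stop at the
first wide level where $b>\tau_k$ or $\epsilon_n>\epsilon$. Suppose that
this happens for every large $k$. At the stopping level, $b\le2\tau_k$ and
\eqref{phase} holds.

If $b>\tau_k$ for infinitely many $k$, apply Lemma \ref{averaging}(i) with
$L=b^{-1/2}$. It gives $|F(E+iy)|=O(1/\tau_k)$ at some $y\le2^{-n_k}$,
contrary to the choice of $\tau_k$. Otherwise $\epsilon_n>\epsilon$ at the
stopping level, which means $\cos\alpha=O(b)$. Then Lemma
\ref{averaging}(ii) contradicts \eqref{fatou}. So for some $k$ the process
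never stops. As $\epsilon$ is arbitrary, the claim follows.

Now take any sequence $y\to0$ and a constant $R$. Let $n$ be the last wide
level with $L=2/(y\Gamma_n)\ge R$. Then $n\to\infty$, and Lemma
\ref{doubling} gives $Lb_n\le CR\epsilon_n\to0$. Letting $R$ tend to
infinity slowly enough, we may apply Lemma \ref{averaging}(i). We conclude
that $\arg F(z)\to\pi/2$ as $z\to E$ nontangentially.

This holds on a set of positive $\nu$-measure. Hence there are $y_0>0$ and
a compact Lebesgue null set $K$ of diameter at most $y_0$, with $\nu(K)>0$,
such that
\[
 |\arg F(x+iy)-\pi/2|\le\tfrac1{10}\qquad
 \text{if }\dist(x,K)\le10y\text{ and }0<y\le y_0 .
\]
For $0<\sigma<y_0/2$, let $\mathcal C_\sigma$ be the curve
\[
 z(x)=x+i\bigl(\sigma+\tfrac1{10}\dist(x,K)\bigr),\qquad
 \min K-y_0\le x\le\max K+y_0 .
\]
On this curve $\Re(-F^2\,dz)\ge\frac12|F|^2\,dx$. Its endpoints stay in a
compact subset of the upper half-plane. By Cauchy's theorem,
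$\int|F(z(x))|^2\,dx$ is therefore bounded independently of $\sigma$.

Let $K_\sigma$ be the $\sigma$-neighborhood of $K$. For $x\in K_\sigma$ we
have $\nu_+([x-\sigma,x+\sigma])\le C\sigma\Im F(z(x))$. Hence
\[
 \nu_+(K)\le\frac1{2\sigma}\int_{K_\sigma}\nu_+([x-\sigma,x+\sigma])\,dx
 \le C\int_{K_\sigma}|F(z(x))|\,dx\le C'|K_\sigma|^{1/2}.
\]
The right side tends to zero with $\sigma$. This contradicts
$\nu_+(K)\ge\nu(K)>0$. \qed

\section{Pure point spectrum and transport}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{ae} and Lemma \ref{trap}, for $\mu$-a.e.\ $E$ the
solution $\psi_E$ satisfies \eqref{decay} and $E$ is an endpoint of a
component of $\R\setminus\Sigma$. There are countably many such endpoints,
so $\mu$ is pure point. By Proposition \ref{cyclic}, $H$ has pure point
spectrum, and every eigenvalue $E$ is an atom of $\mu$ with eigenfunction
$\psi_E$. Hence the two conclusions hold for every eigenvalue. The
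symmetries at the start of Sect.~2 give the remaining cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transport}]
We use the one-energy theorem of \cite{DT03}. It says that if, at one
energy, the transfer matrices between any two sites $j,j'$ have norm at
most $C(1+|j|+|j'|)^\alpha$, then the lower limit in Theorem
\ref{thm:transport} is at least $(p-1-4\alpha)/(1+\alpha)$. We verify this
at $E=0$ for every $\alpha>0$.

At $E=0$, a site with potential $x$ has transfer matrix $U_xS$, where
\[
 U_x=\begin{pmatrix}1&-x\\0&1\end{pmatrix},\qquad
 S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $K_n$ and $K_n'$ be the transfer matrices of the words $W_n0$ and
$W_n'0$, with $K_0=K_0'=S$. Then $K_{n+1}=K_n'U_\lambda K_n$ and
$K_{n+1}'=K_n'U_{-\lambda}K_n$. By induction, for $n\ge1$,
\[
 K_n'=K_n^{-1},\qquad K_{n+1}=K_n^{-1}U_\lambda K_n .
\]
This is the iteration in Shimizu's lemma on discrete groups. If
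$(c_n,d_n)$ denotes the bottom row of $K_n$, then $|c_1|=|\lambda|$ and
\[
 K_{n+1}=\begin{pmatrix}1-\lambda c_nd_n&-\lambda d_n^2\\
 \lambda c_n^2&1+\lambda c_nd_n\end{pmatrix}.
\]
Since $|\lambda|<1$, we get $c_n\to0$ and $d_n\to1$. So $K_n\to U_\lambda$
and $K_n'\to U_{-\lambda}$.

Every interval of integers is a disjoint union of dyadic intervals
$(k2^n,(k+1)2^n]$, with at most two of each length. The transfer matrix of
such an interval is $U_{\pm\lambda}K_n$ or $U_{\pm\lambda}K_n'$. As
$n\to\infty$, these matrices approach $I$ or $U_{\pm2\lambda}$. Given
$\delta>0$, one diagonal conjugation makes the norms of $I$ and
$U_{\pm2\lambda}$ less than $1+\delta$. An interval of length $\ell$
therefore has a transfer matrix of norm at most
$C_\delta(1+\delta)^{2\log_2\ell}$. As $\delta$ is arbitrary, the theorem
follows.
\end{proof}

\end{document}
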